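\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\td}{\mathbb T^d}
\newcommand{\tdn}{\mathbb T_n^d}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\title[Non-equilibrium fluctuations in all dimensions]{Non-equilibrium fluctuations of the weakly asymmetric exclusion process in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the non-equilibrium central limit theorem for the density of an inhomogeneous, weakly asymmetric exclusion process in every dimension $d$. It was known for $d\le 3$ and initial laws close in entropy to a smooth product measure. We allow arbitrary initial configurations with a macroscopic profile, and convergence holds in $\mc D([0,T];H_{-k})$ for every $k>d/2$. The field is centered at its mean. Centering at the hydrodynamic limit produces an explicit extra drift when $d=4$ and, in general, a divergence when $d\ge5$. The proof rests on a Poincar\'e inequality for the law of the process at time $t$, with a constant independent of the size of the system.
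\end{abstract}

\maketitle

\section{Introduction}

The hydrodynamic limit of a particle system is a law of large numbers for its density. The corresponding central limit theorem should lead to the linearized hydrodynamic equation, driven by a conservative Gaussian noise \cite{Spo,KL}. To prove it, one must replace the nonlinear part of the current by a multiple of the density, with an error that is negligible at the scale of the fluctuations. This is the Boltzmann--Gibbs principle of Brox and Rost \cite{BR}. Its classical proofs require a stationary process.

Out of equilibrium, the first results relied on duality and correlation functions. They include reaction-diffusion models \cite{DFL}, the one-dimensional weakly asymmetric exclusion process (WASEP) \cite{DPS,DG}, and the symmetric exclusion process, whose drift is linear, in any dimension \cite{Rav}; see \cite{GK} for a quantitative version of the last result. Chang and Yau \cite{CY} treated the one-dimensional Ginzburg--Landau model.

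The closest work to ours is that of Jara and Menezes \cite{JM}. They consider the WASEP on a torus of side $n$, driven by an arbitrary smooth vector field, and prove convergence of the finite-dimensional laws of the fluctuation field for $d\le3$. Recently, Landim and Sethuraman \cite{LS} treated symmetric gradient speed-change models, again for $d\le 3$, with convergence in $L^1$ in time, and they list $d\ge4$ as an open problem. Both papers need the entropy of the law of the process, relative to a product measure, to be $o(n^{d/2})$. The bound of \cite{JM} is of order $n^{d-2}$ for $d\ge3$, and this is where the restriction on the dimension comes from.

In this article we remove that restriction for the model of \cite{JM}. We also remove the entropy hypothesis and all regularity assumptions on the initial profile, and we obtain a functional limit theorem in the full range of Sobolev spaces in which the field is defined. We then return to the setting of \cite{JM}, recover their central limit theorem, and determine what replaces it for $d\ge4$. Speed-change models are not covered.

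Our starting point is a pointwise inequality for the discrete gradient on the space of configurations, which we call the main lemma. This gradient commutes with stirring, up to a permutation of its components. The commutator with the asymmetric part is absorbed by the dissipation that stirring produces. The interpolation argument of Bakry and \'Emery \cite{BGL} then gives a Poincar\'e inequality for the true law of the process. It bounds variances without any knowledge of means, so no reference measure is needed. Together with a finitely supported corrector, it yields the Boltzmann--Gibbs principle. The use of a Poincar\'e inequality with sensitivity estimates is familiar from stochastic homogenization \cite{NS,GO}, and resolvent methods for quadratic fields of the stationary WASEP appear in \cite{Ass}.

To locate the mean we prove pointwise bounds on the first two derivatives of the semigroup, by means of second-class particles. We then compare the process with a curve of product measures. This step is related to the consistency-stability method of kinetic theory \cite{MM}, although we differentiate the microscopic semigroup instead of the limiting one.

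Section \ref{s2} contains the statements. Sections \ref{s3}--\ref{s5} contain the main lemma, the Boltzmann--Gibbs principle and the central limit theorem. In Section \ref{s6} we estimate the derivatives of the semigroup, and in Section \ref{s7} we apply these estimates to the setting of \cite{JM}. Section \ref{s8} discusses sharpness and limitations. Appendix \ref{sA} constructs a barrier function.

\subsection*{About notations}
The time $T$ is fixed, $n$ is large, and we often omit the index $n$. Constants $C$ do not depend on $n$, on times in $[0,T]$, or on the configuration. On the discrete torus, $\<f,v\>=\sum_x f_xv_x$ and $\|v\|_q^q=\sum_x|v_x|^q$, without normalization. A function $f$ on the continuous torus is identified with $f_x=f(x/n)$. We write $\nabla^n_bf(x)=n(f_{x+b}-f_x)$ and $\Delta_nf(x)=n^2\sum_{y\sim x}(f_y-f_x)$.

\section{Definitions and results}\label{s2}

\subsection{The weakly asymmetric exclusion process}
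Let $\tdn=\Z^d/n\Z^d$ and $\Omega_n=\{0,1\}^{\tdn}$, and let $\mc B$ be the canonical basis of $\Z^d$. Fix a smooth vector field $F$ on $\td=\mathbb R^d/\Z^d$, with components $F_b$, and set
\[
F_{x,x+b}=-F_{x+b,x}=F_b\big(\tfrac{x+b/2}{n}\big).
\]
For a bond $e=\{x,y\}$, $x\sim y$, let $\sigma_e$ be the transposition of $x$ and $y$. Let $\eta^e=\eta\circ\sigma_e$ and $\nabla_eg(\eta)=g(\eta^e)-g(\eta)$. The WASEP is the Markov chain $\eta(t)$ with generator
\[
Lg=\sum_e r_e\nabla_eg,\qquad r_e=n^2+nF_{xy}(\eta_x-\eta_y).
\]
We take $n\ge2\|F\|_\infty$, so that $n^2/2\le r_e\le 3n^2/2$. We write $S_t=e^{tL}$ and $\Gamma g=\sum_er_e(\nabla_eg)^2$. For $v:\tdn\to[0,1]$, $\mu_v$ is the product Bernoulli measure with means $v_x$.

\subsection{The limiting equations}
Given a measurable $u_0:\td\to[0,1]$, let $u$ be the weak solution, with values in $[0,1]$, of
\begin{equation}\label{hyd}
\partial_tu=\Delta u-2\nabla\cdot\big(u(1-u)F\big).
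\end{equation}
By standard parabolic theory it is unique, and it is smooth for $t>0$. For smooth $f$, let $s\mapsto P_{s,t}f$ solve
\[
(\partial_s+\mathbb L_s)P_{s,t}f=0,\quad P_{t,t}f=f,\qquad \mathbb L_s=\Delta+2(1-2u_s)F\cdot\nabla .
\]
This function is continuous with bounded gradient on $[0,t]\times\td$, and smooth for $s>0$. Let $\dot{\mc W}$ be a vector-valued space-time white noise, independent of $X_0$. By the solution of
\begin{equation}\label{SHE}
\partial_tX=\nabla\cdot\Big(\nabla X-2(1-2u)FX-\sqrt{2u(1-u)}\,\dot{\mc W}\Big)
\end{equation}
we mean the process
\[
X_t(f)=X_0(P_{0,t}f)+\int_0^t\!\!\int\sqrt{2u_s(1-u_s)}\;\nabla P_{s,t}f\cdot\mc W(ds,dx).
\]
Let $\phi_m(x)=e^{2\pi i m\cdot x}$ and $\<m\>=(1+|m|^2)^{1/2}$. The Sobolev space $H_{-k}$ has norm $\|X\|_{H_{-k}}^2=\sum_{m\in\Z^d}\<m\>^{-2k}|X(\phi_m)|^2$. The space $\mc D([0,T];H_{-k})$ carries the $J_1$-Skorohod topology.

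\subsection{The Poincar\'e inequality}
For $g:\Omega_n\to\mathbb R$, let $D_xg$ be the value of $g$ with $\eta_x$ set to $1$ minus its value with $\eta_x$ set to $0$. Let
\[
Q(g)=\sum_{x}(D_xg)^2 .
\]
We say that a law $\nu$ satisfies $\mathrm{PI}(A)$ if $\Var_\nu(g)\le A\,E_\nu[Q(g)]$ for all $g$. By the Efron--Stein inequality, every $\mu_v$ satisfies $\mathrm{PI}(1/4)$. This includes every Dirac mass.

\begin{theorem}\label{tP}
If the law of $\eta(0)$ satisfies $\mathrm{PI}(A)$, then the law of $\eta(t)$ satisfies $\mathrm{PI}(\max\{A,3\}e^{\kappa t})$, where $\kappa=8d\|F\|_\infty^2$.
\end{theorem}

\subsection{Density fluctuations}
Let $m_x(t)=\E[\eta_x(t)]$ and
\[
X^n_t(f)=n^{-d/2}\<f,\eta(t)-m(t)\>.
\]
Our main result is the following.

\begin{theorem}\label{tM}
Let $d\ge1$ and $k>d/2$. Assume that:
\begin{itemize}
\item[i)] the initial laws satisfy $\mathrm{PI}(A)$, with $A$ independent of $n$;
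\item[ii)] $n^{-d}\<f,m(0)\>\to\int fu_0$ for all continuous $f$;
\item[iii)] $X^n_0\to X_0$ in law in $H_{-k}$.
\end{itemize}
Then $X^n$ converges in law, in $\mc D([0,T];H_{-k})$, to the solution of \eqref{SHE} with initial condition $X_0$.
\end{theorem}

Here $E[X_0(f)^2]\le A\|f\|_{L^2}^2$, so $X_0(P_{0,t}f)$ is defined by continuity. The range of $k$ cannot be enlarged, since a Dirac mass does not belong to $H_{-d/2}$. For deterministic initial data, i) and iii) are automatic. This gives a statement for arbitrary initial laws, under the hypothesis of the hydrodynamic limit alone.

\begin{corollary}\label{cQ}
Let $d\ge1$ and $k>d/2$. Assume only that $n^{-d}\<f,\eta(0)\>\to\int fu_0$ in probability for all continuous $f$. Let
\[
Z^n_t(f)=n^{-d/2}\big\<f,\eta(t)-\E[\eta(t)\mid\eta(0)]\big\>.
\]
Then the conditional law of $Z^n$ on $\mc D([0,T];H_{-k})$, given $\eta(0)$, converges in probability to the law of the solution of \eqref{SHE} started from $0$.
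\end{corollary}

\subsection{Small initial entropy and the choice of centering}\label{s25}
We now take $u_0$ smooth with values in $(0,1)$, as in \cite{JM}. Then $u$ is smooth up to $t=0$ and, by the maximum principle, it stays away from $0$ and $1$ on $[0,T]$. Let $H_n$ be the entropy of the law of $\eta(0)$ relative to $\mu_{u_0}$. Let $\bar m(t)$ be the mean of the process started from $\mu_{u_0}$, and define
\[
\bar X^n_t(f)=n^{-d/2}\<f,\eta(t)-\bar m(t)\>,\qquad U^n_t(f)=n^{2-d}\<f,\bar m(t)-u_t\>.
\]
The field studied in \cite{JM} is centered at $u_t$, and so it equals $\bar X^n+n^{d/2-2}U^n$.

\begin{theorem}\label{tE}
Let $d\ge1$ and $k>d/2+3$. Assume that $H_n=o(n^{\min\{d/2,\,2\}})$ and that $\bar X_0^n\to X_0$ in law in $H_{-k}$. Then $\bar X^n$ converges in law, in $\mc D([0,T];H_{-k})$, to the solution $X$ of \eqref{SHE} with initial condition $X_0$.
\end{theorem}

To describe $U^n$, consider the random walk on $\Z^d\setminus\{0\}$ with generator
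\begin{equation}\label{S}
\mc SK(z)=2\sum_{z'\sim z,\ z'\ne0}\big(K(z')-K(z)\big).
\end{equation}
For $d\ge3$, let $\mc G_{bb'}<\infty$ be the expected time that this walk, started at $b$, spends in $\{b',-b'\}$. Define
\[
G_b=\big(2F_bu(1-u)-\partial_bu\big)\partial_bu,\qquad \varphi_{b'}=\sum_{b\in\mc B}G_b\,\mc G_{bb'},
\]
\[
R=\sum_{b\in\mc B}\Big\{\tfrac1{12}\partial_b^4u-\tfrac1{12}\partial_b^3\big(F_bu(1-u)\big)-\partial_b\Big(F_b\big[\tfrac14(1-2u)\partial_b^2u+\tfrac12(\partial_bu)^2\big]\Big)\Big\},
\]
and let $U$ solve
\begin{equation}\label{U}
\partial_tU=\Delta U-2\nabla\cdot\big((1-2u)FU\big)+R+2\sum_{b\in\mc B}\partial_b(F_b\varphi_b),\qquad U_0=0.
\end{equation}
The term $R$ is a discretization error, while $\varphi$ comes from correlations between neighboring sites. As in \cite{JM}, let $g_d(n)$ equal $n$ for $d=1$, $\log n$ for $d=2$, and $1$ for $d\ge3$.

\begin{theorem}\label{tU}
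In every dimension, $|U^n_t(f)|\le Cg_d(n)\|f\|_{C^1}$. If $d\ge3$, then $U^n_t(f)\to\int fU_t$ for every smooth $f$, uniformly in $t\in[0,T]$.
\end{theorem}

Applying this to the Fourier modes, we obtain the following.

\begin{corollary}\label{cJM}
Under the hypotheses of Theorem \ref{tE}, the field centered at $u_t$ converges in $\mc D([0,T];H_{-k})$ to $X$ if $d\le3$, and to $X+U$ if $d=4$. If $d\ge5$, it is not tight unless $U\equiv0$ on $[0,T]$.
\end{corollary}

The case $d\le3$ contains \cite[Theorem 2.4]{JM}, which assumes $H_n\le Cn^{d-2}g_d(n)$. The function $U$ vanishes only when the source term in \eqref{U} does. For instance, $U\not\equiv0$ if $F=0$ and $u_0$ is not constant. Thus the change of centering is necessary for $d\ge4$.

\section{The main lemma}\label{s3}

For $x\ne y$, let $\xi_{xy}g$ be the value of $g$ with $(\eta_x,\eta_y)$ set to $(0,1)$ minus its value with $(\eta_x,\eta_y)$ set to $(1,0)$. Write $g=\alpha+\beta\eta_x+\gamma\eta_y+\delta\eta_x\eta_y$, with coefficients that do not depend on $\eta_x,\eta_y$. Then $\xi_{xy}g=\gamma-\beta$, $D_xg=\beta+\delta\eta_y$ and $D_yg=\gamma+\delta\eta_x$. Hence, for a bond $e=\{x,y\}$,
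\begin{equation}\label{xi}
\xi_{xy}g=D_yg(\eta^e)-D_xg(\eta)=D_yg-D_xg-(\eta_x-\eta_y)D_xD_yg,
\end{equation}
\begin{equation}\label{j}
r_e\nabla_eg=j_{xy}\,\xi_{xy}g,\qquad j_{xy}:=n^2(\eta_x-\eta_y)+nF_{xy}(\eta_x-\eta_y)^2 .
\end{equation}
Set $\hat r_{xy}=D_xj_{xy}=n^2+nF_{xy}(1-2\eta_y)$. Since $\xi_{xy}g$ does not depend on $\eta_x$,
\begin{equation}\label{DL}
D_xLg=\sum_{e\not\ni x}r_e\nabla_eD_xg+\sum_{y\sim x}\hat r_{xy}\,\xi_{xy}g .
\end{equation}
By \eqref{xi}, the right-hand side is a Markov generator applied to the function $(x,\eta)\mapsto D_xg(\eta)$. It is the usual generator of a second-class particle at $x$ together with its environment.

\begin{lemma}[Main lemma]\label{main}
For every $g$, pointwise on $\Omega_n$,
\[
LQ(g)-2\sum_xD_xg\,D_xLg\ \ge\ \tfrac13\Gamma g-\kappa Q(g).
\]
\end{lemma}

\begin{proof}
Let $a_{e,x}=D_{\sigma_ex}g(\eta^e)-D_xg(\eta)$. The map $\sigma_e$ permutes the sites, so
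\[
LQ(g)=\sum_{e,x}r_e\big(2a_{e,x}D_xg+a_{e,x}^2\big).
\]
We have $a_{e,x}=\nabla_eD_xg$ if $x\notin e$. If $e=\{x,y\}$, then $a_{e,x}=\xi_{xy}g$ and $\hat r_{xy}-r_e=nF_{xy}(1-\eta_x-\eta_y)$. Thus \eqref{DL} reads
\[
D_xLg=\sum_er_ea_{e,x}+n\sum_{y\sim x}F_{xy}(1-\eta_x-\eta_y)\,\xi_{xy}g .
\]
Discarding the squares $a_{e,x}^2$ with $x\notin e$, we bound the left-hand side of the lemma from below by
\[
\sum_x\sum_{y\sim x}\Big\{\frac{n^2}2(\xi_{xy}g)^2-2n\|F\|_\infty|D_xg|\,|\xi_{xy}g|\Big\}
\ge\frac{n^2}4\sum_x\sum_{y\sim x}(\xi_{xy}g)^2-\kappa Q(g).
\]
The double sum counts each bond twice, and $\Gamma g\le\frac32n^2\sum_{\{x,y\}}(\xi_{xy}g)^2$, the last sum being over bonds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tP}]
Let $g_s=S_{t-s}g$. By Lemma \ref{main},
\[
\frac d{ds}\Big(e^{\kappa s}\,\E\big[Q(g_s)(\eta(s))\big]\Big)\ge\frac13\E\big[\Gamma g_s(\eta(s))\big].
\]
Therefore
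\[
\E\big[Q(g_0)(\eta(0))\big]+\frac13\int_0^t\E\big[\Gamma g_s(\eta(s))\big]ds\le e^{\kappa t}\,\E\big[Q(g)(\eta(t))\big].
\]
Since $g_s(\eta(s))$ is a martingale,
\[
\Var g(\eta(t))=\Var g_0(\eta(0))+\int_0^t\E\big[\Gamma g_s(\eta(s))\big]ds .
\]
Apply $\mathrm{PI}(A)$ to the first term.
\end{proof}

As in \cite{AS}, the Poincar\'e inequality also controls higher moments. If $\nu$ satisfies $\mathrm{PI}(A)$, then for $p\ge2$,
\begin{equation}\label{mom}
\|g-E_\nu g\|_{L^p(\nu)}\le C(p,A)\sup_\eta Q(g)^{1/2}.
\end{equation}
Indeed, suppose that $E_\nu g=0$ and $Q(g)\le1$. Applying $\mathrm{PI}(A)$ to $|g|^p$ gives $E_\nu|g|^{2p}\le(E_\nu|g|^p)^2+Ap^2E_\nu(|g|+1)^{2p-2}$, and \eqref{mom} follows by induction on the integer $p$.

\section{The Boltzmann--Gibbs principle}\label{s4}

In this section and the next we assume the hypotheses of Theorem \ref{tM}. By Theorem \ref{tP}, the law of $\eta(s)$ satisfies $\mathrm{PI}(C)$ for all $s\le T$. We call \emph{local sum} a function $\sum_x\rho_x(\eta)$ in which $\rho_x$ is bounded and depends on the sites within a bounded distance of $x$, uniformly in $n$, $x$ and time. A local sum $\Psi$ satisfies
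\begin{equation}\label{loc}
|\Psi|\le Cn^d,\qquad\Gamma\Psi\le Cn^{d+2},\qquad\Var\Psi(\eta(s))\le Cn^d .
\end{equation}

\subsection{The corrector}
Recall \eqref{S}. The operator $\Pi=1+\mc S/(8d)$ is a symmetric Markov kernel on $\Z^d\setminus\{0\}$, with spectrum in $[0,1]$. Its communicating classes are infinite, so $1$ is not an eigenvalue in $\ell^2$. Hence $\Pi^N\to0$ strongly in $\ell^2$. Fix $b\in\mc B$ and $N\in\mathbb N$. Let $q_0$ be the uniform measure on $\{b,-b\}$, and set
\[
q=\Pi^Nq_0,\qquad K=\frac1{8d}\sum_{i=0}^{N-1}\Pi^iq_0 .
\]
Both functions are even and finitely supported, and we extend them by $0$ at the origin. They satisfy $\mc SK=q-q_0$. Moreover, $q$ is a probability, $\|q\|_2\to0$ as $N\to\infty$, and
\begin{equation}\label{q}
\Var\,(q*\eta(s))_x\le C\|q\|_2^2,
\end{equation}
with $C$ independent of $N$.

\begin{lemma}\label{rep}
Let $\gamma$ be smooth on $[t_0,t_1]\times\td$, where $0\le t_0<t_1\le T$. Let
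\[
I=\int_{t_0}^{t_1}\sum_x\gamma_x\,\eta_x\big\{\eta_{x+b}-(q*\eta)_x\big\}\,ds ,
\]
where $\gamma$ and $\eta$ are evaluated at time $s$. Then $|\E I|\le C_Nn^{d-1}$ and $\Var I\le C_Nn^{d-2}$.
\end{lemma}

\begin{proof}
Let $B(K)=\sum_x\gamma_x\eta_x(K*\eta)_x$, which is a local sum. The operator $\sum_e\nabla_e$ maps $\sum_{x\ne y}c(x,y)\eta_x\eta_y$ to the expression of the same form with kernel
\[
\sum_{x'\sim x,\,x'\ne y}\big(c(x',y)-c(x,y)\big)+\sum_{y'\sim y,\,y'\ne x}\big(c(x,y')-c(x,y)\big).
\]
For $c(x,y)=\gamma_xK(y-x)$, this kernel is $\gamma_x\mc SK(y-x)+O(1/n)$, and it vanishes for large $|y-x|$. The asymmetric part of $L$ maps a local sum to $n$ times a local sum. Also, $B(q_0)-\sum_x\gamma_x\eta_x\eta_{x+b}$ is $1/n$ times a local sum. The integrand of $I$ therefore equals
\[
-n^{-2}(\partial_s+L)B(K)+n^{-1}\Psi_s
\]
for a local sum $\Psi_s$. By Dynkin's formula, $\int_{t_0}^{t_1}(\partial_s+L)B(K)\,ds$ is the increment of $B(K)$ minus a martingale increment with bracket $\int\Gamma B(K)\,ds$. Now use \eqref{loc}.
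\end{proof}

\subsection{The hydrodynamic limit}
We extend $m(s)$ to a piecewise constant function on $\td$.

\begin{lemma}\label{hl}
We have $m\to u$ in $L^2([0,T]\times\td)$. For $\gamma$ as in Lemma \ref{rep},
\begin{equation}\label{u2}
\int_{t_0}^{t_1}n^{-d}\sum_x\gamma_x\,\E[\eta_x\eta_{x+b}]\,ds\longrightarrow\int_{t_0}^{t_1}\!\!\int\gamma u^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{j},
\begin{equation}\label{Lf}
L\<f,\eta\>=\<\Delta_nf,\eta\>+\sum_{x,b}F_{x,x+b}\nabla_b^nf(x)\,(\eta_x+\eta_{x+b}-2\eta_x\eta_{x+b}).
\end{equation}
Taking expectations with $f=m(s)$ gives
\[
\frac d{ds}\|m\|_2^2\le-\sum_b\|\nabla_b^nm\|_2^2+Cn^d .
\]
Thus $\int_0^T\sum_b\|\nabla^n_bm\|_2^2\,ds\le Cn^d$. For smooth $f$, \eqref{Lf} also shows that $n^{-d}\<f,m(s)\>$ is Lipschitz in $s$, uniformly in $n$. The first bound controls the high Fourier modes of $m$, and the second makes each mode equicontinuous. So $m$ is relatively compact in $L^2$.

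Let $\tilde u$ be the limit along a subsequence. For fixed $N$, also $q*m\to\tilde u$. By \eqref{q},
\[
\big|\E[\eta_x(q*\eta)_x]-m_x(q*m)_x\big|\le C\|q\|_2 .
\]
Use Lemma \ref{rep}, let $n\to\infty$ and then $N\to\infty$. This gives \eqref{u2} with $\tilde u$ in place of $u$. By \eqref{Lf}, $\tilde u$ is a weak solution of \eqref{hyd} with initial condition $u_0$. Hence $\tilde u=u$.
\end{proof}

\subsection{Replacement at the scale of the fluctuations}

\begin{theorem}[Boltzmann--Gibbs principle]\label{BG}
For $0<t_0<t_1\le T$, $b\in\mc B$ and smooth $\gamma$,
\[
\lim_{n\to\infty}n^{-d}\Var\Big(\int_{t_0}^{t_1}\sum_x\gamma_x\big(\eta_x\eta_{x+b}-2u_x\eta_x\big)\,ds\Big)=0 .
\]
\end{theorem}

\begin{proof}
By Lemma \ref{rep}, for fixed $N$ we may replace the integrand by
\[
W_s=\sum_x\gamma_x\eta_x\big\{(q*\eta)_x-2u_x\big\}.
\]
Since $q$ is even and $q(0)=0$, we have $D_xW_s=2\gamma_x\{(q*\eta)_x-u_x\}+O_N(1/n)$. Theorem \ref{tP} and \eqref{q} give
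\[
n^{-d}\Var W_s\le C\|q\|_2^2+Cn^{-d}\|q*m(s)-u_s\|_2^2+C_Nn^{-2}.
\]
The function $u$ is continuous on $[t_0,t_1]\times\td$, so the time integral of the middle term tends to $0$ by Lemma \ref{hl}. Since $\Var\int W_s\,ds\le T\int\Var W_s\,ds$, the upper limit in question is at most $C\|q\|_2^2$. Let $N\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{tM}}\label{s5}

\subsection{The associated martingales}
For $H$ smooth on $[t_0,t_1]\times\td$, Dynkin's formula gives
\begin{equation}\label{dyn}
X^n_{t_1}(H_{t_1})=X^n_{t_0}(H_{t_0})+n^{-d/2}\int_{t_0}^{t_1}(\Theta_s-\E\Theta_s)\,ds+M^n_{t_0,t_1}(H),
\end{equation}
where $\Theta_s=(\partial_s+L)\<H_s,\cdot\>(\eta(s))$. The martingale has jumps of size at most $2n^{-d/2}\|H\|_\infty$, and its predictable bracket is
\begin{equation}\label{br}
\int_{t_0}^{t_1}n^{-d}\sum_{x,b}\frac{r_{\{x,x+b\}}}{n^2}\,(\eta_x-\eta_{x+b})^2\,(\nabla_b^nH_s(x))^2\,ds .
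\end{equation}
By Lemma \ref{hl}, the mean of \eqref{br} converges to $\int_{t_0}^{t_1}\!\int2u(1-u)|\nabla H|^2$. By \eqref{loc}, its variance is $O(n^{-d})$.

The martingale central limit theorem \cite[Chapter VIII]{JS} now shows that any finite family of these martingales converges to the corresponding Wiener integrals
\[
\int_{t_0}^{t_1}\!\!\int\sqrt{2u(1-u)}\,\nabla H\cdot\mc W(ds,dx).
\]
The limiting brackets are deterministic, so this convergence also holds conditionally on $\eta(0)$, in probability. In particular it holds jointly with $X^n_0$, with $\mc W$ independent of $X_0$.

\subsection{Convergence of finite-dimensional laws}
Fix a smooth $f$ and $0<\eps<t\le T$, and take $H_s=P_{s,t}f$ on $[\eps,t]$. In $\Theta_s$, which is given by \eqref{Lf}, we may replace discrete derivatives and $F_{x,x+b}$ by their limits. This changes $\Theta_s$ by $1/n$ times a local sum, which is negligible in \eqref{dyn}. By Theorem \ref{BG} we may then replace $\eta_x\eta_{x+b}$ by $2u_x\eta_x$. What remains is $\<(\partial_s+\mathbb L_s)H_s,\eta\>=0$. Therefore
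\begin{equation}\label{mild}
X^n_t(f)-X^n_\eps(P_{\eps,t}f)-M^n_{\eps,t}(P_{\cdot,t}f)\longrightarrow0\quad\text{in }L^2 .
\end{equation}
For any smooth $\phi$, Theorem \ref{tP} and \eqref{dyn} on $[0,\eps]$ give
\[
\limsup_{n\to\infty}\E\big[|X^n_\eps(P_{\eps,t}f)-X^n_0(\phi)|^2\big]\le C\|P_{\eps,t}f-\phi\|_{L^2}^2+C_\phi\,\eps .
\]
Let $n\to\infty$, then $\eps\to0$, and then $\phi\to P_{0,t}f$ in $L^2$. We obtain $X^n_t(f)\to X_t(f)$ in law. All errors were estimated in $L^2$, so the argument applies simultaneously to finitely many pairs $(t,f)$, including $t=0$.

\subsection{Tightness}
Apply \eqref{dyn} with $H$ equal to the real or imaginary part of $\phi_m$. By \eqref{Lf}, $Q(n^{-d/2}\Theta_s)\le C\<m\>^4$. Hence \eqref{mom} gives, for every $p\ge2$,
\[
\|X^n_s(\phi_m)\|_{L^p}\le C_p,\qquad\|n^{-d/2}(\Theta_s-\E\Theta_s)\|_{L^p}\le C_p\<m\>^2 .
\]
The bracket \eqref{br} is at most $C\<m\>^2(t_1-t_0)$, and the jumps vanish uniformly. It follows that each $X^n_\cdot(\phi_m)$ is tight, with continuous limit points.

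By the Burkholder--Davis--Gundy inequality, the supremum of $|X^n_s(\phi_m)|$ over any interval of length $\<m\>^{-2}$ has $L^p$ norm at most $C_p$. Covering $[0,T]$ by $C\<m\>^2$ such intervals, we get
\[
\E\Big[\sup_{s\le T}|X^n_s(\phi_m)|^2\Big]\le C_p\<m\>^{4/p}.
\]
Choose $p$ with $2k-4/p>d$. Then the contribution of the modes $|m|>\ell$ to $\E\sup_s\|X^n_s\|_{H_{-k}}^2$ tends to $0$ as $\ell\to\infty$, uniformly in $n$. This proves tightness in $\mc D([0,T];H_{-k})$, with continuous limit points, and completes the proof of Theorem \ref{tM}. \qed

\begin{proof}[Proof of Corollary \ref{cQ}]
There are sets $\mc A_n\subset\Omega_n$, of initial probability tending to $1$, on which the empirical measure converges uniformly to $u_0\,dx$, in a metric for weak convergence. Theorem \ref{tM} applies, with $X_0=0$, to every sequence of Dirac masses at configurations in $\mc A_n$. Hence the conditional law of $Z^n$ converges uniformly on $\mc A_n$.
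\end{proof}

\section{Derivatives of the semigroup}\label{s6}

For smooth $f$, define the following functions of $\eta$:
\[
\Phi_t=S_t\<f,\cdot\>,\qquad w_t(x)=D_x\Phi_t,\qquad\psi_t(x,y)=D_xD_y\Phi_t .
\]
Note that $\psi_t(x,x)=0$. By \eqref{DL} and the maximum principle, $|w_t(x)|\le\|f\|_\infty$.

Let $p_t$ be the kernel of $e^{t\Delta_n}$. We use the classical random walk estimates
\begin{equation}\label{hk}
\|p_t\|_\infty\le C\big\{(1+n^2t)^{-d/2}+n^{-d}\big\},\qquad\|\nabla^n_bp_t\|_1\le C\min\{n,t^{-1/2}\}.
\end{equation}
By the semigroup property, $\|\nabla^n_b\nabla^n_{b'}p_t\|_1\le C\min\{n^2,t^{-1}\}$.

\subsection{Two second-class particles}
The \emph{marked process} $(Y_s,Y'_s,\eta(s))$ has two marks at distinct sites. A transition at the bond $e$ applies $\sigma_e$ to both marks and to $\eta$. Its rate is $\hat r_{zz'}$ if $e=\{z,z'\}$ with $z$ marked and $z'$ unmarked, and it is $r_e$ otherwise. Let $\hat L$ be the generator of this process, and $\hat\E$ the expectation.

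We apply $D_xD_y$ to $L\Phi_t$, using \eqref{xi} and \eqref{j}. Each bond other than $\{x,y\}$ gives the corresponding term of $\hat L\psi_t$. If $x\sim y$, the transition at $\{x,y\}$ leaves $\psi_t$ unchanged, while $D_xD_yj_{xy}=-2nF_{xy}$. Thus
\[
\partial_t\psi_t=\hat L\psi_t-2nF_{xy}\,\xi_{xy}\Phi_t\,\mathbf 1\{x\sim y\},\qquad \psi_0=0,
\]
and so
\begin{equation}\label{psi}
\psi_t(x,y)(\eta)=-2\,\hat\E_{x,y,\eta}\int_0^t\mathbf 1\{Y_s\sim Y'_s\}\,F_{Y_sY'_s}\;n\,\xi_{Y_sY'_s}\Phi_{t-s}(\eta(s))\,ds .
\end{equation}
The next lemma is proved in Appendix \ref{sA}.

\begin{lemma}\label{bar}
There is an even function $h:\tdn\to[0,\infty)$ such that, for all $x\ne y$ and all $\eta$,
\[
\hat\E_{x,y,\eta}\int_0^T\mathbf 1\{Y_s\sim Y'_s\}\,ds\le Ch(y-x).
\]
It satisfies $\|h\|_1\le C$ and $\|h\|_\infty\le Cn^{-2}g_d(n)$. If $d\ge3$, then also $\|h\|_4\le Cn^{-2}$.
\end{lemma}

\subsection{Pointwise bounds}

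\begin{lemma}\label{pt}
For $t\le T$, uniformly in $\eta$,
\[
n|\xi_{xy}\Phi_t|\le C\|\nabla f\|_\infty\ \ \text{for }x\sim y,\qquad|\psi_t(x,y)|\le C\|\nabla f\|_\infty\,h(y-x)\ \ \text{for all }x,y .
\]
\end{lemma}

\begin{proof}
Let $M(t)$ be the supremum of $n|\xi_{xy}\Phi_s|$ over $s\le t$, $x\sim y$ and $\eta$. By \eqref{psi} and Lemma \ref{bar},
\begin{equation}\label{psiM}
|\psi_t(x,y)|\le CM(t)\,h(y-x).
\end{equation}
It therefore suffices to bound $M(T)$.

\emph{The case $d\ge2$.} For $e=\{x,y\}$ we have $r_e\nabla_eD_xg=j_{xy}D_xD_yg$ and $\hat r_{xy}(\eta_x-\eta_y)=j_{xy}$. With \eqref{xi}, these identities turn \eqref{DL} into
\begin{equation}\label{w}
\begin{split}
\partial_tw_t(x)=(L+\Delta_n)w_t(x)&+\sum_{y\sim x}nF_{xy}(1-2\eta_y)\big(w_t(y)-w_t(x)\big)\\
&-2\sum_{y\sim x}j_{xy}\psi_t(x,y).
\end{split}
\end{equation}
Here $L$ acts on $\eta$ and $\Delta_n$ acts on $x$, so the two operators commute.

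By \eqref{xi} and \eqref{psiM}, for $x\sim y$ the quantities $n(w_t(y)-w_t(x))$ and $n\xi_{xy}\Phi_t$ differ by at most $Cn^{-1}g_d(n)M(t)$. The first sum in \eqref{w} is thus bounded by $CM(t)$. Since $j_{yx}=-j_{xy}$, the second sum equals $n^{-1}\sum_b\nabla_b^n\Xi_b(x-b)$, where
\[
\Xi_b(x)=j_{x,x+b}\,\psi_t(x,x+b),\qquad|\Xi_b|\le Cg_d(n)M(t).
\]
Write Duhamel's formula for \eqref{w}, with the semigroup $e^{t\Delta_n}S_t$ and the initial condition $w_0=f$. Apply $\nabla_b^n$ and move all discrete derivatives onto the kernel. The operator $S_t$ is a contraction in the supremum norm, so \eqref{hk} gives
\[
M(t)\le\|\nabla f\|_\infty+C\int_0^t\frac{M(s)}{\sqrt{t-s}}\,ds+C\,\frac{g_d(n)\log n}{n}\,M(t).
\]
We used that $M$, and hence the integral, is nondecreasing in $t$. For large $n$ the last term can be absorbed. Gronwall's lemma for weakly singular kernels gives $M(T)\le C\|\nabla f\|_\infty$.

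\emph{The case $d=1$.} Let $x\ne y$ and $e=\{x,x'\}$ with $x'\ne y$. Checking the two values of $\eta_{x'}$, we find
\[
\xi_{xy}(r_e\nabla_eg)=\hat r_{xx'}\big\{\xi_{x'y}g(\eta^e)-\xi_{xy}g(\eta)\big\}.
\]
The bonds at $y$ are analogous. If $x\sim y$, the bond $\{x,y\}$ contributes $-2n^2\xi_{xy}g$, by \eqref{j}. Thus $(x,y,\eta)\mapsto\xi_{xy}\Phi_t(\eta)$ evolves under the marked process, modified so that adjacent marks do not swap and are killed at rate $2n^2$.

Let $\rho$ be the distance between the marks. Set $\chi(\rho)=1-e^{-a\rho/n}$ with $a=4\|F\|_\infty+1$, and regard killing as a jump to $\rho=0$. The distance decreases by one at a rate of at least $2(n^2-n\|F\|_\infty)$. It increases by one at a rate of at most $2(n^2+n\|F\|_\infty)$. Moreover,
\[
\frac{\chi(\rho+1)-\chi(\rho)}{\chi(\rho)-\chi(\rho-1)}=e^{-a/n}\le\frac{n-\|F\|_\infty}{n+\|F\|_\infty}.
\]
Hence $\chi(\rho)$ is superharmonic. The bound $|\xi_{xy}\Phi_t|\le C\|f'\|_\infty\chi(\rho)$ holds at $t=0$, and therefore at all times. Take $\rho=1$.
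\end{proof}

In particular, by Schur's test, the matrix $\psi_t(\cdot,\cdot)(\eta)$ satisfies
\begin{equation}\label{op}
\|\psi_t\|_{\ell^2\to\ell^2}\le C\|\nabla f\|_\infty\quad\text{for every }\eta .
\end{equation}

\section{Proofs of Theorems \ref{tE} and \ref{tU}}\label{s7}

We work in the setting of Section \ref{s25}. Since $u$ is smooth, $\|P_{s,t}f\|_{C^3}\le C\|f\|_{C^3}$.

\subsection{Comparison with product measures}
For $v:\tdn\to[0,1]$ and a bond $e=\{x,y\}$, define
\[
J_{xy}(v)=E_{\mu_v}[j_{xy}]=n^2(v_x-v_y)+nF_{xy}(v_x+v_y-2v_xv_y),
\]
\[
\mc L_nv(x)=-\sum_{y\sim x}J_{xy}(v),\qquad G_e(v)=J_{xy}(v)(v_y-v_x).
\]
Under $\mu_v$, the functions $j_{xy}$ and $\xi_{xy}g$ are independent. Hence \eqref{xi} and \eqref{j} give
\[
E_{\mu_v}[Lg]=\sum_x\mc L_nv(x)\,E_{\mu_v}[D_xg]+\sum_{e=\{x,y\}}G_e(v)\,E_{\mu_v}[D_xD_yg].
\]
Also $\partial_{v_x}E_{\mu_v}[g]=E_{\mu_v}[D_xg]$. Let $v_s$ be a $C^1$ curve of profiles. Differentiating $E_{\mu_{v_s}}[\Phi_{t-s}]$ in $s$, we obtain
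\begin{equation}\label{cmp}
E_{\mu_{v_0}}[\Phi_t]-\<f,v_t\>=\int_0^tE_{\mu_{v_s}}\Big[\<\mc L_nv_s-\dot v_s,w_{t-s}\>+\sum_eG_e(v_s)\,\psi_{t-s}(e)\Big]ds .
\end{equation}
The coefficients $G_e$ are those that appear in the entropy production in \cite{JM}. Taylor expansion around the midpoints of the bonds gives, uniformly on $[0,T]\times\tdn$,
\begin{equation}\label{tay}
\mc L_nu_s-\partial_su_s=n^{-2}R_s+O(n^{-3}),\qquad G_{\{x,x+b\}}(u_s)=G_b(s,\tfrac xn)+O(n^{-1}).
\end{equation}
Take $v_s=u_s$ in \eqref{cmp} and use Lemmas \ref{bar} and \ref{pt}. This proves the first assertion of Theorem \ref{tU}.

Next, let $v_s$ solve $\dot v=\mc L_nv$ from an arbitrary profile $v_0$. This flow preserves $[0,1]^{\tdn}$, because $\mc L_nv(x)\ge0$ when $v_x=0$ and $\mc L_nv(x)\le0$ when $v_x=1$. We have
\[
\frac12\frac d{ds}\|v\|_2^2=\sum_eG_e(v)\le-\frac12\sum_b\|\nabla_b^nv\|_2^2+Cn^d,
\]
so $\int_0^T\sum_e|G_e(v_s)|\,ds\le Cn^d$. By \eqref{cmp} and Lemma \ref{pt},
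\begin{equation}\label{mf}
\big|E_{\mu_{v_0}}[\Phi_t]-\<f,v_t\>\big|\le C\|\nabla f\|_\infty\,n^{d-2}g_d(n),
\end{equation}
uniformly in $v_0$. This uniformity allows us to identify the linear response.

\begin{lemma}\label{lin}
For $0\le s\le t\le T$,
\[
\big\|E_{\mu_{u_s}}[w_{t-s}]-P_{s,t}f\big\|_2^2\le C\|f\|_{C^3}^2\,n^{d-2}g_d(n).
\]
\end{lemma}

\begin{proof}
We treat $s=0$, since the general case is the same with $u_s$ as initial profile. Assume that $\|f\|_{C^3}=1$. Let $v$ solve $\dot v=\mc L_nv$, and let $\theta=v-u$. Then
\[
J_{xy}(v)-J_{xy}(u)=n^2(\theta_x-\theta_y)+nF_{xy}\big[(1-2u_y)\theta_x+(1-2u_x)\theta_y-2\theta_x\theta_y\big].
\]
The bracket is at most $C(|\theta_x|+|\theta_y|)$ in absolute value. Testing the equation for $\theta$ against $\theta$ and using \eqref{tay}, we get $\frac d{ds}\|\theta\|_2^2\le C\|\theta\|_2^2+Cn^{d-4}$. Hence $\|\theta_s\|_2^2\le C(\|\theta_0\|_2^2+n^{d-4})$.

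Now test the equation against $P_{s,t}f$. The terms linear in $\theta$ cancel, up to an error of at most $Cn^{-1}\|\theta_s\|_1\le C(n^{d-2}+\|\theta_s\|_2^2)$. The quadratic term is at most $C\|\theta_s\|_2^2$, and \eqref{tay} contributes $O(n^{d-2})$. Together with \eqref{mf}, this yields
\[
\big|E_{\mu_{u_0+\theta_0}}[\Phi_t]-\<f,u_t\>-\<P_{0,t}f,\theta_0\>\big|\le C\big(\|\theta_0\|_2^2+n^{d-2}g_d(n)\big).
\]
The polynomial $v\mapsto E_{\mu_v}[\Phi_t]$ has gradient $E_{\mu_v}[w_t]$ and Hessian $E_{\mu_v}[\psi_t]$, and the Hessian is bounded by \eqref{op}. Let $\zeta=E_{\mu_{u_0}}[w_t]-P_{0,t}f$. Subtracting the case $\theta_0=0$ and using Taylor's formula, we obtain
\[
|\<\zeta,\theta_0\>|\le C\big(\|\theta_0\|_2^2+n^{d-2}g_d(n)\big)
\]
whenever $u_0+\theta_0$ takes values in $[0,1]$. Since $\|\zeta\|_\infty\le2$ and $u_0$ is bounded away from $0$ and $1$, we may take $\theta_0=c\zeta$ with a small constant $c>0$. This gives the lemma.
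\end{proof}

\subsection{Proof of Theorem \ref{tE}}
Write $\mu=\mu_{u_0}$. We decompose
\[
\bar X^n_t(f)=\bar X^n_0(P_{0,t}f)+Z^n_t(f)+\mc R_t(f)(\eta(0)),
\]
where
\[
\mc R_t(f)=n^{-d/2}\big\{\Phi_t-E_\mu[\Phi_t]-\<P_{0,t}f,\eta-u_0\>\big\}.
\]
The convergence of $\bar X^n_0$ implies the hypothesis of Corollary \ref{cQ}. So $(\bar X^n_0,Z^n)$ converges in law to a pair with independent components. Since $u$ is smooth, the map $X_0\mapsto X_0(P_{0,t}\,\cdot)$ is continuous from $H_{-k}$ to $\mc C([0,T];H_{-k})$. It remains to prove that $\sup_t\|\mc R_t\|_{H_{-k}}\to0$ in probability.

We use a second-order concentration argument in the spirit of \cite{BGS}. Let $\eta^y$ be $\eta$ with the value at $y$ flipped. By \cite[Theorem 2]{BBLM}, there is a universal $C$ such that, for every product measure $\mu$, every $g$ and every $p\ge2$,
\begin{equation}\label{bblm}
\|(g-E_\mu g)_+\|_{L^p(\mu)}\le C\sqrt p\,\Big\|\Big(\sum_y\big(g(\eta)-g(\eta^y)\big)_+^2\Big)^{1/2}\Big\|_{L^p(\mu)} .
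\end{equation}
Assume that $\|f\|_{C^3}=1$, and let
\[
W=Q(\mc R_t(f))^{1/2}=n^{-d/2}\|w_t-P_{0,t}f\|_2 .
\]
Lemma \ref{lin}, the Efron--Stein inequality for each $w_t(x)$, and Lemma \ref{pt} give
\[
E_\mu[W^2]\le Cn^{-2}g_d(n)+C\|h\|_1\|h\|_\infty\le Cn^{-2}g_d(n).
\]
For fixed $\eta$, choose a unit vector $a\in\ell^2$ with $W(\eta)=n^{-d/2}\<a,w_t(\eta)-P_{0,t}f\>$. Then
\[
W(\eta)-W(\eta^y)\le n^{-d/2}\Big|\sum_xa_x\,\psi_t(x,y)(\eta)\Big| .
\]
By \eqref{op}, $\sum_y(W(\eta)-W(\eta^y))_+^2\le Cn^{-d}$. Apply \eqref{bblm} first to $W$ and then to $\pm\mc R_t(f)$, which have mean zero under $\mu$. For general $f$, we get
\begin{equation}\label{Rp}
\|\mc R_t(f)\|_{L^p(\mu)}\le C\|f\|_{C^3}\Big(\frac{\sqrt{p\,g_d(n)}}n+\frac p{n^{d/2}}\Big).
\end{equation}

Choose $p=p_n$ with $(H_n+\log n)/p_n\to0$ and $p_n=o(n^{\min\{d/2,\,2\}})$. The expression in parentheses in \eqref{Rp} then tends to $0$. We have the crude bound $|\partial_t\mc R_t(f)|\le Cn^{d+2}\|f\|_{C^3}$. Take a time grid of mesh $n^{-d-3}$. The maximum over this grid costs a factor $(Cn^{d+3})^{1/p}\le C$ in $L^p(\mu)$, and so
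\[
\Big\|\sup_{t\le T}|\mc R_t(\phi_m)|\Big\|_{L^{p}(\mu)}\le o(1)\<m\>^3,
\]
uniformly in $m$. Since $k>d/2+3$, Minkowski's inequality shows that $\sup_t\|\mc R_t\|_{H_{-k}}$ tends to $0$ in $L^{p_n}(\mu)$ norm.

Thus, for any $\delta>0$ and large $n$, the event $\mc A=\{\sup_t\|\mc R_t\|_{H_{-k}}>\delta\}$ satisfies $\mu(\mc A)\le e^{-p_n}$. By the entropy inequality \cite[Appendix 1]{KL}, its probability under the law of $\eta(0)$ is at most $(H_n+\log2)/p_n$, which tends to $0$. \qed

\subsection{Proof of Theorem \ref{tU}}
The first assertion has been proved. Let $d\ge3$, take $v_s=u_s$ in \eqref{cmp}, and multiply by $n^{2-d}$. By \eqref{tay} and Lemma \ref{lin}, the first term converges to $\int_0^t\!\int R_s\,P_{s,t}f$, uniformly in $t$. The integrand of the second term is bounded, and up to $O(1/n)$ it equals
\[
I_n(s)=n^{-d}\sum_{x,b}G_b(s,\tfrac xn)\,n^2E_{\mu_{u_s}}\big[\psi_{t-s}(x,x+b)\big].
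\]
We claim that, for each $\delta>0$ and uniformly for $t-s\ge\delta$,
\begin{equation}\label{claim}
I_n(s)\longrightarrow-2\sum_{b,b'}\mc G_{bb'}\int G_b\,F_{b'}\,\partial_{b'}P_{s,t}f\,dx .
\end{equation}
After an integration by parts, \eqref{claim} gives
\[
U^n_t(f)\longrightarrow\int_0^t\!\!\int\Big(R+2\sum_b\partial_b(F_b\varphi_b)\Big)P_{s,t}f\,dx\,ds=\int fU_t ,
\]
which is the theorem.

To prove the claim, write the time variable in \eqref{psi} as $\tau/n^2$, and fix $\tau_0>0$. The rates at the bounded number of bonds that touch the marks are $n^2+O(n)$. Hence, for $\tau\le\tau_0$ and up to an error $O(\tau_0/n)$ in total variation, the following two statements hold:
\begin{itemize}
\item[a)] the marks move as two stirring particles, whose difference is, up to sign, the walk \eqref{S} as long as it does not wrap around the torus;
\item[b)] the marked process is the one in which \emph{all} bonds have rates $r_e$, so that its component $\eta$ is the WASEP started from $\mu_{u_s}$.
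\end{itemize}

\emph{Times $\tau>\tau_0$.} Let $\pi_{\tau_0}$ be the law of the walk \eqref{S} at time $\tau_0$, started at $b$. By the Markov property and Lemmas \ref{bar} and \ref{pt}, these times contribute at most $C\hat\E[n^2h(Y'-Y)]$ to $n^2\psi$, the marks being evaluated at $\tau=\tau_0$. Recall that $\|n^2h\|_4\le C$. By a) and H\"older's inequality, the upper limit of this contribution as $n\to\infty$ is at most
\[
C\|\pi_{\tau_0}\|_{4/3}\le C\|\pi_{\tau_0}\|_2^{1/2}.
\]
This tends to $0$ as $\tau_0\to\infty$, because $\mc S$ has no kernel in $\ell^2$.

\emph{Times $\tau\le\tau_0$.} Use the process in b), and write $\tilde w(y)=w_{t-s-\tau/n^2}(y)(\eta(\tau/n^2))$. By \eqref{xi} and Lemma \ref{pt}, the factor $n\xi\Phi$ at the bond $\{y,y+b'\}$ is $\nabla^n_{b'}\tilde w(y)+O(1/n)$, and it is bounded. By Theorem \ref{tP} and Lemmas \ref{bar} and \ref{pt},
\[
\Var\big(\nabla^n_{b'}\tilde w(y)\big)\le Cn^2\|h\|_2^2\le Cn^2\|h\|_1^{2/3}\|h\|_4^{4/3}\le Cn^{-2/3}.
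\]
Therefore, on the event that the marks occupy the bond $\{x+z,x+z+b'\}$, we may replace $n\xi\Phi$ by $\nabla^n_{b'}\E[\tilde w](x+z)$, at a cost $O(n^{-1/3})$. By a), the probability of this event converges to a number $\pi_\tau(b;z,b')$ that does not depend on $x$, and large values of $z$ are uniformly negligible.

By \eqref{w} and Lemma \ref{pt}, $|(\partial_t-L)w|\le Cn$. Hence $\E[\tilde w]=E_{\mu_{u_s}}[w_{t-s}]+O(\tau_0/n)$. Summation by parts and Lemma \ref{lin} now give, for each fixed $z$,
\[
n^{-d}\sum_xG_b(s,\tfrac xn)\,F_{b'}(\tfrac xn)\,\nabla^n_{b'}\E[\tilde w](x+z)\longrightarrow\int G_bF_{b'}\,\partial_{b'}P_{s,t}f\,dx .
\]
Finally, $\int_0^{\tau_0}\sum_z\pi_\tau(b;z,b')\,d\tau\to\mc G_{bb'}$ as $\tau_0\to\infty$. This proves \eqref{claim}. \qed

\section{Discussion and concluding remarks}\label{s8}

\subsection{Sharpness of Theorem \ref{tE}}
For $d\le4$, the exponent $d/2$ in the entropy hypothesis cannot be increased. Take $F=e_1$ and $u_0\equiv1/2$, so that $\bar m\equiv1/2$. Fix $0<\delta<d/4$, and set $a=n^{\delta/2-d/4}$ and $\ell=\lfloor n^{\delta/4}\rfloor$. Start the process from $\mu_{1/2+\theta_0}$, where
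\[
\theta_0(x)=a\big[\cos(2\pi\ell x_1)+\cos(2\pi(\ell+1)x_1)\big].
\]
Then $H_n\le Cn^{d/2+\delta}$. For large $k$, the field $\bar X^n_0$ converges in $H_{-k}$ to a white noise.

For $v=1/2+\theta$, the equation $\dot v=\mc L_nv$ reads
\[
\dot\theta_x=\Delta_n\theta_x+2n(\theta_x\theta_{x+e_1}-\theta_{x-e_1}\theta_x).
\]
Duhamel's formula and \eqref{hk} give $\|\theta_t-p_t*\theta_0\|_\infty\le Ca^2$. Insert this in the quadratic term and test against $f=\sin(2\pi x_1)$. For $t>0$, we obtain
\[
n^{-d}\<f,\theta_t\>=-\big(1+o(1)\big)\frac{e^{-4\pi^2t}}{4\pi}\,\frac{a^2}{\ell^2}+O(a^3),
\]
where $a=o(\ell^{-2})$. By \eqref{mf}, $|\E\bar X^n_t(f)|$ is of order $n^{\delta/2}$. Its variance is bounded, by Theorem \ref{tP}. Hence $\bar X^n_t(f)$ is not tight.

For $d\ge5$ we have not determined the optimal entropy exponent in Theorem \ref{tE}. This does not affect Theorem \ref{tM} or Corollary \ref{cQ}, which have no entropy hypothesis.

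\subsection{Speed-change models}
Lemma \ref{main} uses that the part of the rates of order $n^2$ does not depend on the configuration. For the models of \cite{LS}, the commutator between $D_x$ and the generator is of order $n^2$ instead of $n$, and our argument does not absorb it. Their fluctuations in dimension $d\ge4$ are not settled here.

\appendix

\section{Proof of Lemma \ref{bar}}\label{sA}

For $\phi:\tdn\to\mathbb R$, write $|\nabla|\phi(z)=\sum_{z'\sim z}|\phi(z')-\phi(z)|$. Let $\mc K=\int_0^\infty e^{-\lambda t}p_{2t}\,dt$ be the kernel of $(\lambda-2\Delta_n)^{-1}$. By \eqref{hk}, $n\big\||\nabla|\mc K\big\|_1\le C\lambda^{-1/2}$. Fix $\lambda\ge1$, independent of $n$, so large that
\[
\rho\longmapsto\mathbf 1_{\{0\}}+2\|F\|_\infty\,n\,|\nabla|(\mc K*\rho)
\]
has Lipschitz constant at most $1/2$ in $\ell^1$. Its fixed point $\rho$ is nonnegative, is invariant under the lattice symmetries fixing the origin, and satisfies $\|\rho\|_1\le2$. Set $h=\mc K*\rho$. Then
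\begin{equation}\label{heq}
2\Delta_nh+2\|F\|_\infty\,n\,|\nabla|h=\lambda h-\mathbf 1_{\{0\}},
\end{equation}
and $\|h\|_q\le2\|\mc K\|_q$ for every $q$.

The bounds on $\|h\|_1$ and $\|h\|_\infty$ follow by integrating $\|p_t\|_1=1$ and \eqref{hk}. For $d\ge3$, we use $\|p_t\|_4\le\|p_t\|_\infty^{3/4}$ to get
\[
\|\mc K\|_4\le C\int_0^\infty e^{-\lambda t}\big\{(1+n^2t)^{-3d/8}+n^{-3d/4}\big\}\,dt\le Cn^{-2}.
\]

By symmetry, $\beta=h(0)-h(z)$ is the same for all $z\sim0$. At the origin, \eqref{heq} reads
\[
4dn^2\beta=1-\lambda h(0)+4d\|F\|_\infty n|\beta| .
\]
Since $h(0)\to0$, we have $\beta\ge1/(8dn^2)$ for large $n$.

In the marked process, the difference $z=Y'-Y$ jumps to each nonzero neighbor at a rate within $2n\|F\|_\infty$ of $2n^2$. The only other transition is $z\mapsto-z$, which leaves $h$ unchanged. Compare this with \eqref{heq} at a point $z\ne0$. When $z\sim0$, the jump to the origin is missing, and its term in \eqref{heq} is at least $2n^2\beta\ge1/(4d)$. Therefore
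\[
\hat Lh\le\lambda h-\frac1{4d}\,\mathbf 1\{z\sim0\}.
\]
Applying Dynkin's formula to $e^{-\lambda s}h(Y'_s-Y_s)\ge0$, we conclude that
\[
\hat\E_{x,y,\eta}\int_0^T\mathbf 1\{Y_s\sim Y'_s\}\,ds\le4d\,e^{\lambda T}h(y-x).
\]
This proves Lemma \ref{bar}. \qed

\begin{thebibliography}{99}

\bibitem{AS} S. Aida and D. Stroock. Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities. \emph{Math. Res. Lett.} 1 (1994).

\bibitem{Ass} S. Assing. A resolvent-type method for estimating time integrals of quadratic fluctuations in weakly asymmetric exclusion. arXiv:1103.2802.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{BGS} S. Bobkov, F. G\"otze and H. Sambale. Higher order concentration of measure. \emph{Commun. Contemp. Math.} 21 (2019).

\bibitem{BBLM} S. Boucheron, O. Bousquet, G. Lugosi and P. Massart. Moment inequalities for functions of independent random variables. \emph{Ann. Probab.} 33 (2005).

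\bibitem{BR} T. Brox and H. Rost. Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities. \emph{Ann. Probab.} 12 (1984).

\bibitem{CY} C.-C. Chang and H.-T. Yau. Fluctuations of one-dimensional Ginzburg--Landau models in nonequilibrium. \emph{Comm. Math. Phys.} 145 (1992).

\bibitem{DFL} A. De Masi, P. Ferrari and J. Lebowitz. Reaction-diffusion equations for interacting particle systems. \emph{J. Stat. Phys.} 44 (1986).

\bibitem{DPS} A. De Masi, E. Presutti and E. Scacciatelli. The weakly asymmetric simple exclusion process. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 25 (1989).

\bibitem{DG} P. Dittrich and J. G\"artner. A central limit theorem for the weakly asymmetric simple exclusion process. \emph{Math. Nachr.} 151 (1991).

\bibitem{GK} B. Gess and V. Konarovskyi. A quantitative central limit theorem for the simple symmetric exclusion process. arXiv:2408.01238.

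\bibitem{GO} A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39 (2011).

\bibitem{JS} J. Jacod and A. Shiryaev. \emph{Limit Theorems for Stochastic Processes}. Second edition, Springer, 2003.

\bibitem{JM} M. Jara and O. Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.

\bibitem{KL} C. Kipnis and C. Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.

\bibitem{LS} C. Landim and S. Sethuraman. Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$. arXiv:2609.37897.

\bibitem{MM} S. Mischler and C. Mouhot. Kac's program in kinetic theory. \emph{Invent. Math.} 193 (2013).

\bibitem{NS} A. Naddaf and T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183 (1997).

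\bibitem{Rav} K. Ravishankar. Fluctuations from the hydrodynamical limit for the symmetric simple exclusion in $\Z^d$. \emph{Stochastic Process. Appl.} 42 (1992).

\bibitem{Spo} H. Spohn. \emph{Large Scale Dynamics of Interacting Particles}. Springer, 1991.

\end{thebibliography}

\end{document}
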